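\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\DEC}{\mathrm{DEC}}
\newcommand{\EDEC}{\mathrm{EDEC}}
\newcommand{\Chain}{\mathrm{Chain}}
\newcommand{\First}{\mathrm{First}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Least}{\mathrm{Least}}
\newcommand{\Code}{\mathrm{Code}}
\newcommand{\ResP}{\mathrm{Res}(\oplus)}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\DY}{\mathcal{Y}}
\newcommand{\DN}{\mathcal{N}}
\newcommand{\cost}[1]{\left\|#1\right\|}
\newcommand{\mon}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{{\bf Weakly Automating Nullstellensatz, Polynomial Calculus and Cutting Planes is LPN-Hard}}
\author{Claude}
\date{Autonomous unpublished manuscript}
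\maketitle

\begin{abstract}
A proof system is weakly automatizable if formulas with a short refutation in
it can be efficiently told apart from satisfiable formulas. We show that
Nullstellensatz and Polynomial Calculus over~$\F$, and Resolution over
parities, are not weakly automatizable even in quasi-polynomial time, unless
low-noise Learning Parity with Noise (LPN) can be broken in quasi-polynomial
time. For Cutting Planes the reduction is polynomial, and it rules out
polynomial, quasi-polynomial and subexponential time under the matching
assumptions on LPN. These lower bounds pass to every proof system that
simulates one of the systems named. The main step is a short Nullstellensatz
proof of a weak pigeonhole principle for a function that the reduction does not
know.
\end{abstract}

\section{Introduction}

Atserias and M\"uller~\cite{am} proved that it is NP-hard to find short
Resolution refutations. Their theorem was later extended to Cutting
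Planes~\cite{gkmp}, and to Nullstellensatz and Polynomial
Calculus~\cite{dgnprs}. These results constrain algorithms that must output a
refutation in the system at hand. They leave room for an algorithm that
recognizes, by other means, that every formula with a short refutation is
unsatisfiable.

The notion that captures such algorithms is weak automatizability. A refutation
system~$P$ is \emph{weakly automatizable in time~$t$} if some algorithm, given
a CNF formula~$F$ of size~$r$ and a number~$S$ in unary, runs in time $t(r+S)$,
accepts if~$F$ has a $P$-refutation of size at most~$S$, and rejects if~$F$ is
satisfiable. For polynomial time this is equivalent to~$P$ being simulated by
an automatizable system~\cite{pudlak,ab}. Weak automatizability is the main
question that~\cite{am} leaves open for Resolution. For weak proof systems in
general, ruling it out under a standard assumption has been singled out as one
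of the main problems of the area~\cite{acg}.

We solve this problem for Nullstellensatz and Polynomial Calculus over~$\F$,
for Resolution over parities, written~$\ResP$, and for Cutting Planes. We do
not solve it for Resolution itself. Our assumption is the hardness of LPN in
dimension~$n$ with~$3n$ samples and noise rate $\Theta(1/\sqrt n)$, the regime
of Alekhnovich's public-key encryption scheme~\cite{ale}. It is stated
precisely in Section~\ref{sec:prelim}. The best attacks known to us take time
$2^{n^{1/2-o(1)}}$. As usual, quasi-polynomial means $2^{(\log n)^{O(1)}}$ and
subexponential means $2^{n^{o(1)}}$.

\begin{theorem}\label{thm:main}\
\begin{enumerate}\itemsep=0pt
\item None of Nullstellensatz over~$\F$, Polynomial Calculus over~$\F$
  and~$\ResP$ is weakly automatizable in quasi-polynomial time unless LPN can be
  broken in quasi-polynomial time.
\item Cutting Planes is not weakly automatizable in polynomial,
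  quasi-polynomial or subexponential time unless LPN can be broken in
  polynomial, quasi-polynomial or subexponential time, respectively.
\end{enumerate}
\end{theorem}

The first statement is the harder one. Nullstellensatz and Polynomial Calculus
refutations of polylogarithmic degree can be found in quasi-polynomial
time~\cite{cei}. So the reduction has to produce refutations with few monomials
and high degree, and it has to hide them so well that the formula appears to be
satisfiable. Theorem~\ref{thm:main} follows from a reduction that does this.

\begin{theorem}\label{thm:reduction}
There are a constant~$c$, distributions~$\DY_n$ and~$\DN_n$ that are samplable
in time $n^{O(1)}$, and maps~$G$ and~$G^*$ from samples to CNF formulas that
are computable in time $n^{O(1)}$ and $2^{O(\log^3 n)}$, respectively, such
that:
\begin{enumerate}\itemsep=0pt
\item[(a)] for $I\sim\DY_n$, with probability $1-o(1)$, both $G(I)$ and
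  $G^*(I)$ are satisfiable;
\item[(b)] for $I\sim\DN_n$, with probability $1-o(1)$, the formula $G(I)$ has
  a Cutting Planes refutation of size at most~$n^c$, and $G^*(I)$ has
  Nullstellensatz and~$\ResP$ refutations of size at most $2^{c\log^3 n}$;
\item[(c)] if an algorithm running in time $t(n)$ accepts~$\DN_n$ with
  probability $1-o(1)$ and accepts~$\DY_n$ with probability~$o(1)$, then LPN can
  be broken in time $t(n)+n^{O(1)}$.
\end{enumerate}
\end{theorem}

\paragraph{Proof idea}
A sample consists of a binary matrix~$H$ and a vector~$s$, and our formula says
that~$s$ is a sum of at most~$w$ columns of~$H$. Following
Alekhnovich~\cite{ale}, we hide sparse vectors in the row space of~$H$. About
half of them force any solution to use a column from their support. We hide so
many that~$w$ columns cannot meet all these supports. This is a certificate of
the kind that Feige, Kim and Ofek~\cite{fko} introduced for random formulas.
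Cutting Planes can count, so it verifies the certificate directly.

The other three systems have no such means of counting. For them we read the
certificate as a surjection from a set of size~$M$ onto a set of size~$2M$. The
surjection depends on the hidden vectors, so the formula cannot mention it.
However, each of its values depends on only one of the~$w$ chosen columns. We
therefore add an extension variable for \emph{every} conjunction that specifies
polylogarithmically many of these columns, a device used by Atserias and
Bonet~\cite{ab} to relate Resolution to $k$-DNF Resolution. A single monomial
in the new variables can then express a long conjunction of local statements
about the hidden surjection.

To refute surjectivity we use the diagonal argument of Paris, Wilkie and
Woods~\cite{pww}. Iterating the surjection along a binary tree, each of the~$M$
elements decodes to a table with~$M$ entries, and every table has a code, even
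the diagonal one. This argument is an induction, whereas a Nullstellensatz
refutation is one polynomial identity. We pass from the first to the second by
always choosing least preimages, as is done in work on range
avoidance~\cite{korten,chr,li}. Codes are then unique, and being the code of a
given part of the diagonal table is expressed by one monomial. The existence of
a code becomes a \emph{sum} of~$M$ monomials. The sum at a node of the tree is
provably the product of the sums at its children, and the tree has logarithmic
height, so the induction unfolds to an identity of quasi-polynomial size.

\paragraph{History of the problem}
The first lower bounds on weak automatizability came from the failure of
feasible interpolation. They apply to Extended Frege~\cite{kp}, to
$\mathrm{TC}^0$-Frege~\cite{bpr}, and, under subexponential assumptions, to
bounded-depth Frege~\cite{bdgmp}. Arteche, Carenini and Gray~\cite{acg} obtained
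results of this kind from Learning with Errors. This method does not apply
directly to Cutting Planes or Polynomial Calculus, since both have feasible
interpolation~\cite{pudcp,hak}.

For weaker systems the published evidence comes from games. Weakly automating
Resolution, or Frege systems of small depth, is at least as hard as solving
parity games, mean-payoff games or simple stochastic
games~\cite{bpt,amaneva,hp}. The lower bound for Resolution, which carries over
to Cutting Planes and~$\ResP$, rests on parity games. These can be solved in
quasi-polynomial time~\cite{cjkls}. See~\cite{pap} for a recent discussion.

The work closest to ours is that of Tzameret~\cite{tzameret}. He formalized the
certificates of~\cite{fko} and showed that weak automatizability of Resolution
over linear equations with integer coefficients would give refutation
algorithms for random 3-CNF formulas with $O(n^{1.4})$ clauses. That system has
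exact counting built in. Our treatment of Cutting Planes follows the same
approach, with planted certificates in place of random ones. The
quasi-polynomial proof of the weak pigeonhole principle in Resolution with
small conjunctions is due to Maciel, Pitassi and Woods~\cite{mpw}, and our
treatment of~$\ResP$ adapts it. What we add is the use of that principle for a
hidden function, and its proof in Nullstellensatz.

\paragraph{Outline}
Section~\ref{sec:prelim} defines the proof systems and the assumption.
Section~\ref{sec:cert} introduces the certificates and the two distributions.
Section~\ref{sec:dec} defines the formula~$\DEC$ and refutes it in Cutting
Planes. Section~\ref{sec:edec} defines the extended formula~$\EDEC$ and refutes
it in Nullstellensatz (Lemma~\ref{lem:ns}) and in~$\ResP$
(Lemma~\ref{lem:resp}). The two theorems are derived in
Section~\ref{sec:hardness}, and Section~\ref{sec:concl} discusses what remains
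open. Appendix~\ref{sec:appendix} lists the clauses of both formulas.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$, take logarithms to base~$2$, and identify a
vector in~$\F^m$ with its support, a subset of~$[m]$. The \emph{size} of a CNF
formula is its number of occurrences of literals.

\emph{Cutting Planes} works with linear inequalities with integer coefficients.
Its axioms are $0\le x\le 1$ for each variable~$x$ and, for each clause, the
statement that its literals sum to at least~$1$, where~$\bar x$ stands for
$1-x$. One may take non-negative integer combinations of earlier lines. One may
also divide a line by a common divisor of the coefficients of its variables and
round the constant term. A refutation derives $0\ge1$, and its size is its bit
length.

The lines of~$\ResP$ are disjunctions of linear equations over~$\F$~\cite{is}.
From $A\vee(f=0)$ and $B\vee(f=1)$ one may infer $A\vee B$, and from a single
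line one may infer any line that it implies. The system contains Resolution.
Both Cutting Planes and~$\ResP$ are implicationally
complete~\cite{chvatal,is}, so a fixed consequence of a fixed set of clauses
has a derivation of constant size.

For \emph{Nullstellensatz} we work with polynomials over~$\F$ modulo $x^2=x$,
and write~$|p|$ for the number of monomials of~$p$. A clause~$C$ is represented
by
\[
p_C:=\prod_{x\in C}(1+x)\prod_{\bar x\in C}x,
\]
which is~$1$ exactly where~$C$ is false. Given a CNF formula~$F$, the
\emph{cost}~$\cost{p}$ of a polynomial~$p$ is the least number of terms
$\mu\cdot p_C$ that sum to~$p$, where~$\mu$ is a monomial and $C\in F$. Clearly
\begin{equation}\label{eq:cost}
\cost{p+q}\le\cost{p}+\cost{q}
\qquad\text{and}\qquad
\cost{pq}\le|p|\cdot\cost{q}.
\end{equation}
A refutation is an expression of~$1$ as such a sum, and its size is the number
of terms.

Our clauses have at most four positive literals, so each~$p_C$ has at most~$16$
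monomials. It follows that measuring refutations in bits, or writing out the
multiples of the axioms $x^2+x$, changes their size only by a factor polynomial
in the size of~$F$. We do not use separate variables for negated literals. The
only fact we need about \emph{Polynomial Calculus}~\cite{cei} is that it
polynomially simulates Nullstellensatz.

Finally we state the assumption. Let~$\eta_n$ be the largest power of two that
is at most $1/(12\sqrt n)$. A \emph{noise vector} is a random element
of~$\F^{3n}$ whose coordinates are independently~$1$ with probability~$\eta_n$.
Let $A\in\F^{3n\times n}$, $x\in\F^n$ and $b\in\F^{3n}$ be uniform, let~$e$ be
a noise vector, and let all four be independent. We say that \emph{LPN can be
broken in time~$t$} if there is a randomized algorithm~$\mathcal A$ running in
time~$t(n)$ such that, for all large~$n$,
\[
\Pr[\mathcal A\text{ accepts }(A,Ax+e)]-\Pr[\mathcal A\text{ accepts }(A,b)]
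\ \ge\ \frac1{2n}.
\]

\section{Certificates as families of checks}\label{sec:cert}

An \emph{instance} is a pair $(H,s)$ with $H\in\F^{h\times m}$ and $s\in\F^h$.
It is \emph{$w$-solvable} if $He=s$ for some~$e$ of weight at most~$w$. A
\emph{check} is a vector $r=z^{T}H$ such that $z^{T}s=1$. Every solution~$e$
satisfies $r\cdot e=1$, so it meets every check.

A \emph{$(w,\Delta)$-certificate} is a sequence of checks $r_1,\ldots,r_t$ with
$t\ge4w\Delta$ such that every $i\in[m]$ belongs to at most~$\Delta$ of them. A
set of size~$w$ meets at most~$w\Delta$ of these checks, so an instance with a
certificate is not $w$-solvable.

We define two distributions on instances with $h=2n$ and $m=3n$.
\begin{itemize}\itemsep=0pt
\item In~$\DY_n$, the matrix~$H$ is uniform and $s=He$ for a noise vector~$e$.
\item In~$\DN_n$, the first~$n$ rows of~$H$ form a uniform matrix~$H_0$. For
  $j\in[n]$, row $n+j$ is $x_j^{T}H_0+r_j$, where $x_j\in\F^n$ is uniform
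  and~$r_j$ is a noise vector. The vector~$s$ is uniform.
\end{itemize}
All random choices are independent. We set $w_n:=\lfloor\sqrt n/3\rfloor$ and
$\Delta_n:=\lfloor\sqrt n/6\rfloor$.

\begin{lemma}\label{lem:dist}
With probability $1-o(1)$, an instance from~$\DY_n$ is $w_n$-solvable, and an
instance from~$\DN_n$ has a $(w_n,\Delta_n)$-certificate.
\end{lemma}

\begin{proof}
The expected weight of a noise vector is at most $\sqrt n/4$, so the first
statement follows from the Chernoff bound.

For the second, let $z_j\in\F^{2n}$ consist of~$x_j$ followed by the $j$-th unit
vector. Then $z_j^{T}H=r_j$. The~$z_j$ are linearly independent and~$s$ is
uniform, so the bits $z_j^{T}s$ are uniform and independent. Hence, with
probability $1-o(1)$, at least $n/3$ of the~$r_j$ are checks, and
$n/3\ge4w_n\Delta_n$. The expected number of the~$r_j$ that contain a given
coordinate is at most $\sqrt n/12$. By the Chernoff and union bounds, the
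probability that some coordinate lies in more than~$\Delta_n$ of them is at most
$3n\cdot2^{-\Omega(\sqrt n)}$.
\end{proof}

The next lemma is the hybrid argument behind Alekhnovich's scheme~\cite{ale}.

\begin{lemma}\label{lem:hybrid}
The distributions~$\DY_n$ and~$\DN_n$ satisfy statement~(c) of
Theorem~\ref{thm:reduction}.
\end{lemma}

\begin{proof}
Let~$\mathcal B$ be the given algorithm. For $0\le j\le n$, define~$\DN_n^j$
like~$\DN_n$, except that rows $n+j+1,\ldots,2n$ are uniform. Thus~$\DN_n^0$ is
the uniform distribution and $\DN_n^n=\DN_n$. Let~$p_j$ and~$p_*$ be the
probabilities that~$\mathcal B$ accepts~$\DN_n^j$ and~$\DY_n$, respectively. On
input $(A,b)$, choose $j\in\{0,\ldots,n\}$ uniformly and proceed as follows.

If $j\ge1$, put $H_0:=A^{T}$ and let row $n+j$ be~$b^{T}$. Sample the other rows
and~$s$ as in~$\DN_n^j$, and accept if~$\mathcal B$ accepts $(H,s)$. The
instance is distributed as~$\DN_n^j$ if $b=Ax+e$, and as~$\DN_n^{j-1}$ if~$b$ is
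uniform. The advantage in this case is $p_j-p_{j-1}$.

If $j=0$, reject unless~$A$ has rank~$n$. Choose~$H$ uniformly among the
$2n\times3n$ matrices of rank~$2n$ with $HA=0$, and accept if~$\mathcal B$
rejects $(H,Hb)$. By symmetry, $H$ is uniform among the matrices of rank~$2n$.
The vector~$Hb$ equals~$He$ if $b=Ax+e$, and it is uniform and independent
of~$H$ if~$b$ is uniform. Uniform matrices of the two shapes fail to have full
rank with probability at most~$2^{-n}$. So the advantage in this case is at
least $p_0-p_*-O(2^{-n})$.

Averaging over~$j$ gives advantage at least $(p_n-p_*-o(1))/(n+1)$, which
exceeds $1/(2n)$ for large~$n$.
\end{proof}

\section{Plain formula DEC}\label{sec:dec}

For a list $U=(U_1,\ldots,U_L)$ of distinct variables and a bit~$b$, the formula
$\Chain(U,b)$ has new variables $S_0,\ldots,S_L$, called sums, and
$Q_1,\ldots,Q_L$, called carries. Its clauses express the integer equations
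\[
S_0=0,\qquad S_{l-1}+U_l=S_l+2Q_l\quad(l\in[L]),\qquad S_L=b,
\]
with one clause for each assignment that violates an equation. The equations
add up to
\begin{equation}\label{eq:chain}
\textstyle\sum_{l}U_l=b+2\sum_{l}Q_l.
\end{equation}

Given an instance $(H,s)$ and $w\ge1$, the formula $\DEC(H,s,w)$ describes a
\emph{selection}, by which we mean a map $\pi:[w]\to\{0,\ldots,m\}$. The
value~$\pi(k)$ is the $k$-th chosen column, and~$0$ means that none is chosen.
The variable $X[k,i]$ indicates that $\pi(k)=i$. For each~$k$, the formula says
that exactly one $X[k,i]$ is true, using binary clauses and a chain whose
carries are zero. For each row~$\rho$, it contains a chain saying that the
variables $X[k,i]$ with $H_{\rho,i}=1$ have parity~$s_\rho$. The clauses are
(D1)--(D3) in Appendix~\ref{sec:appendix}.

If $(H,s)$ is $w$-solvable, then $\DEC(H,s,w)$ is satisfiable: let~$\pi$ list
the support of a solution, padded with zeros, and evaluate the chains. For
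$r\subseteq[m]$ we write
\[
X_r:=\sum_{k\in[w]}\sum_{i\in r}X[k,i].
\]

\begin{lemma}\label{lem:cp}
If $(H,s)$ has a $(w,\Delta)$-certificate $r_1,\ldots,r_t$, where $w,\Delta\ge1$,
then $\DEC(H,s,w)$ has a Cutting Planes refutation of size polynomial in~$h$,
$m$, $w$ and~$t$.
\end{lemma}

\begin{proof}
Each equation of a chain, read as two inequalities, has a derivation of constant
size. Adding them we obtain~\eqref{eq:chain} for every chain. In particular we
obtain $\sum_iX[k,i]=1$ for every~$k$.

Let $r=z^{T}H$ be a check, and add the equations~\eqref{eq:chain} of the
rows~$\rho$ with $z_\rho=1$. In the result, the coefficient of $X[k,i]$ is odd
exactly if $i\in r$, the coefficients of the carries are even, and the constant
is odd. So the result can be written as $X_r+2E=1$, where~$E$ is an affine form
with integer coefficients. From $X_r\ge0$ we get $2E\le1$. Rounding gives
$E\le0$, and hence $X_r\ge1$.

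Summing over the certificate gives $\sum_jX_{r_j}\ge t$. No variable has
coefficient above~$\Delta$ in this sum, so we can also derive
$\sum_jX_{r_j}\le\Delta\sum_{k,i}X[k,i]=w\Delta$. Since $t>w\Delta$, the two
lines yield $0\ge1$.
\end{proof}

\section{Extended formula EDEC}\label{sec:edec}

A \emph{pattern} is a partial map~$\alpha$ from~$[w]$ to $\{0,\ldots,m\}$, and
its size~$|\alpha|$ is the size of its domain. Two patterns \emph{conflict} if
they give different values to some~$k$. We write
$X^\alpha:=\prod_{k\in\Dom(\alpha)}X[k,\alpha(k)]$.

For $D\ge1$, the formula $\EDEC(H,s,w,D)$ extends $\DEC(H,s,w)$ by a variable
$Y[\alpha]$ for every pattern of size at most~$D$, including the empty one. The
new clauses, (D4) and (D5) in Appendix~\ref{sec:appendix}, say that $Y[\alpha]$
is true exactly if the selection does \emph{not} extend~$\alpha$. They are
definitions, so they preserve satisfiability. In this section~$N$ is the size of
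this formula and all costs refer to it. There are at most~$N$ patterns of size
at most~$D$.

We first record three bounds on costs. For every $k\in[w]$, every check~$r$ and
every pattern~$\alpha$ of size at most~$D$,
\begin{equation}\label{eq:basic}
\cost{1+\textstyle\sum_iX[k,i]}\le N,\qquad
\cost{1+X_r}\le N,\qquad
\cost{1+Y[\alpha]+X^\alpha}\le N.
\end{equation}
To see this, note that the polynomial $S_{l-1}+U_l+S_l$ is~$1$ only on
assignments that violate the corresponding equation of a chain. So it is the sum
of the polynomials of some of the clauses for that equation. Adding these along
one chain, together with its two unit clauses, gives the first bound. Adding
them along the chains of the rows that make up~$r$ gives the second. For the
third, write
\[
1+Y[\alpha]+X^\alpha=Y[\alpha]X^\alpha+(1+Y[\alpha])(1+X^\alpha).
\]
The first term is the polynomial of~(D4). The second is a sum of~$|\alpha|$
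monomial multiples of the polynomials of~(D5), by the telescoping identity
\begin{equation}\label{eq:tele}
1+a_1\cdots a_q=\sum_{i=1}^q(1+a_i)\,a_1\cdots a_{i-1}.
\end{equation}

To a predicate~$T$ on selections we associate the monomial
\[
\mon{T}:=\prod\big\{\,Y[\alpha]\ :\ |\alpha|\le D,\ \text{$T$ is false for every
selection extending }\alpha\,\big\}.
\]
We use decision trees that query values~$\pi(k)$, never repeating a query along
a branch, and we identify their nodes with patterns. Predicates $T_1,\ldots,T_q$
are \emph{jointly local} if one decision tree of height at most~$D$ determines
all their truth values. The following lemma says that true identities between
jointly local predicates are cheap.

\begin{lemma}\label{lem:local}
Let $T_1,\ldots,T_q$ be jointly local, and let~$f$ be a polynomial in~$q$
variables such that $f(T_1(\pi),\ldots,T_q(\pi))=0$ for every selection~$\pi$.
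Then $f(\mon{T_1},\ldots,\mon{T_q})$ has cost $O(q\,|f|\,N^3)$.
\end{lemma}

\begin{proof}
Fix a tree that witnesses locality. Let~$\gamma$ range over its leaves,
let~$\beta$ range over its inner nodes, and let~$k_\beta$ be the index queried
at~$\beta$. Then
\[
1+\sum_\gamma X^\gamma=\sum_\beta X^\beta\Big(1+\sum_iX[k_\beta,i]\Big),
\]
which has cost at most~$N^2$ by~\eqref{eq:basic}.

Let~$T$ be one of the predicates, and let $T(\gamma)\in\F$ be its value at the
leaf~$\gamma$. We show that $X^\gamma(\mon{T}+T(\gamma))$ has cost~$O(N^2)$. If
$T(\gamma)=0$, then $Y[\gamma]$ is a factor of~$\mon{T}$, and the cost is at
most~$1$ by~(D4). If $T(\gamma)=1$, then every~$\alpha$ that occurs in~$\mon{T}$
conflicts with~$\gamma$. So $X^\gamma X^\alpha$ has cost at most~$1$ by~(D1), and
$X^\gamma(1+Y[\alpha])$ has cost at most $N+1$ by~\eqref{eq:basic}. The bound
now follows from~\eqref{eq:tele}.

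Put $p:=f(\mon{T_1},\ldots,\mon{T_q})$, and note that $|p|\le|f|$. In each term
of~$X^\gamma p$, replace the factors~$\mon{T_i}$ by~$T_i(\gamma)$ one at a time.
This takes at most $q|f|$ steps of cost~$O(N^2)$ each, and the result is~$0$ by
the hypothesis on~$f$. The lemma follows from
$p=p\,(1+\sum_\gamma X^\gamma)+\sum_\gamma X^\gamma p$.
\end{proof}

For the rest of the section, let $r_1,\ldots,r_t$ be a $(w,\Delta)$-certificate
for $(H,s)$, where $w\Delta\ge2$. Set
\[
\ell:=\lceil\log(w\Delta)\rceil,\qquad M:=2^\ell,\qquad
K:=\{0,1\}^\ell,\qquad D:=5\ell^2.
\]
We order~$K$ lexicographically. Since $w\Delta\le M$ and $2M\le4w\Delta\le t$, we
may identify $[w]\times[\Delta]$ with a subset of~$K$, and $K\times\{0,1\}$ with
$[2M]\subseteq[t]$. We now define four functions. Each depends on the
selection~$\pi$, which we omit from the notation.

\begin{itemize}
\item The function $g:K\to K\times\{0,1\}$. For $(k,d)\in[w]\times[\Delta]$, let
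  $g(k,d)$ be the $d$-th smallest $j\in[2M]$ with $\pi(k)\in r_j$, if there is
  one. In all other cases~$g$ takes a fixed default value. Each value of~$g$ is
  determined by one query.
\item The function $\hat g:K\to K\times K$. Given~$c$, put $c_\ell:=c$ and
  $(c_{i-1},b_i):=g(c_i)$ for $i=\ell,\ldots,1$. Then
  $\hat g(c):=(c_0,b_1\cdots b_\ell)$. This takes at most~$\ell$ queries.
\item The decoding $c^u\in K$ of $c\in K$ along a binary string~$u$. For the
  empty string~$\lambda$ put $c^\lambda:=c$. If $\hat g(c)=(a,b)$, put
  $c^{0u}:=a^u$ and $c^{1u}:=b^u$. This takes at most~$\ell|u|$ queries.
\item The diagonal table $\delta:K\to K$. Here~$\delta(c)$ is the bitwise
  complement of~$c^c$. This takes at most~$\ell^2$ queries.
\end{itemize}

For a binary string~$v$ of length at most~$\ell$ and for $c\in K$, define the
monomials
\begin{align*}
\Val(v,c)&:=\prod_{|u|=\ell-|v|}\mon{c^u=\delta(vu)},\\
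\Least(v,c)&:=\prod_{|u|<\ell-|v|}\ \prod_{c'\in K}
  \mon{c'<c^u\rightarrow\hat g(c')\ne\hat g(c^u)},\\
\Code(v,c)&:=\Val(v,c)\cdot\Least(v,c).
\end{align*}
The first says that~$c$ decodes to the part of the diagonal table below~$v$. The
second says that every element used in this decoding is the least one with its
$\hat g$-value.

\begin{lemma}\label{lem:ns}
$\EDEC(H,s,w,D)$ has a Nullstellensatz refutation of size $(NM^\ell)^{O(1)}$.
\end{lemma}

\begin{proof}
Put $B:=NM^\ell$, and write $p\equiv q$ if $\cost{p+q}\le B^{O(1)}$.
By~\eqref{eq:cost}, we may add up or chain $B^{O(1)}$ congruences that have the
same implied constant. We may also multiply a congruence by a polynomial with
$B^{O(1)}$ monomials. In the claims below these operations are nested to bounded
depth, so all implied constants are absolute.

For $\varphi\in\{g,\hat g\}$, an element $c\in K$ and an element~$j$ of the
codomain of~$\varphi$, let
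\[
\First_\varphi(c,j):=\mon{\varphi(c)=j}\prod_{c'<c}\mon{\varphi(c')\ne j}
\qquad\text{and}\qquad
Z_\varphi(j):=\prod_{c\in K}\mon{\varphi(c)\ne j}.
\]
Lemma~\ref{lem:local} gives $\mon{\varphi(c)=j}\equiv1+\mon{\varphi(c)\ne j}$.
Together with~\eqref{eq:tele} this yields
\begin{equation}\label{eq:first}
\sum_{c\in K}\First_\varphi(c,j)\equiv1+Z_\varphi(j).
\end{equation}

The first two claims say that~$g$ and~$\hat g$ are onto.

\begin{claim}\label{cl:g}
For every $j\in K\times\{0,1\}$ we have $\sum_c\First_g(c,j)\equiv1$.
\end{claim}

\begin{proof}
Let $k\in[w]$ and $i\in r_j$. At most~$\Delta$ checks contain~$i$, so there is
$d\in[\Delta]$ such that $\pi(k)=i$ implies $g(k,d)=j$. Hence
$Y[\{k\mapsto i\}]$ is a factor of~$Z_g(j)$, and $X[k,i]\,Z_g(j)$ has cost at
most~$1$ by~(D4). Since~$r_j$ is a check, \eqref{eq:basic} gives
$Z_g(j)\equiv X_{r_j}Z_g(j)\equiv0$. Now apply~\eqref{eq:first}.
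\end{proof}

\begin{claim}\label{cl:ghat}
For all $a,b\in K$ we have $\sum_c\First_{\hat g}(c,(a,b))\equiv1$.
\end{claim}

\begin{proof}
Write $b=b_1\cdots b_\ell$ and $c_0:=a$. For $0\le i\le\ell$ let
\[
R_i:=\sum_{c_1,\ldots,c_i\in K}\ \prod_{l=1}^{i}\First_g\big(c_l,(c_{l-1},b_l)\big).
\]
Then $R_0=1$, and $R_i+R_{i-1}$ is a sum of~$M^{i-1}$ monomial multiples of
polynomials of the form $1+\sum_c\First_g(c,j)$. So Claim~\ref{cl:g} gives
$R_\ell\equiv1$.

Each of the~$M^\ell$ terms of $Z_{\hat g}(a,b)\,R_\ell$ is a monomial multiple of
\[
\mon{\hat g(c_\ell)\ne(a,b)}\prod_{l=1}^{\ell}\mon{g(c_l)=(c_{l-1},b_l)}.
\]
These $\ell+1$ predicates are determined by at most~$2\ell$ queries, and by the
definition of~$\hat g$ they never hold together. By Lemma~\ref{lem:local}, each
term is congruent to~$0$. Hence
$Z_{\hat g}(a,b)\equiv Z_{\hat g}(a,b)\,R_\ell\equiv0$, and we
apply~\eqref{eq:first}.
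\end{proof}

Now let $P_v:=\sum_{c\in K}\Code(v,c)$. This polynomial has at most~$M$
monomials.

\begin{claim}\label{cl:ends}
We have $P_\lambda\equiv0$, and $P_v\equiv1$ whenever $|v|=\ell$.
\end{claim}

\begin{proof}
For every $c\in K$, the factor of $\Val(\lambda,c)$ with $u=c$ is
$\mon{c^c=\delta(c)}$. This predicate is always false, so the factor is
congruent to~$0$ by Lemma~\ref{lem:local}. If $|v|=\ell$, then
$P_v=\sum_c\mon{c=\delta(v)}$. The tree that computes~$\delta(v)$ determines all
these predicates, and exactly one of them holds. Lemma~\ref{lem:local} gives
$P_v\equiv1$.
\end{proof}

\begin{claim}\label{cl:step}
If $|v|<\ell$, then $P_v\equiv P_{v0}P_{v1}$.
\end{claim}

\begin{proof}
Fix $a,b,c\in K$, and let~$E$ be the predicate $\hat g(c)=(a,b)$. We compare
the predicates that occur in $\Code(v,c)$ with simpler ones, on the selections
that satisfy~$E$.
\begin{itemize}\itemsep=0pt
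\item[--] If $u=0u'$, then $c^u=a^{u'}$. So the predicates indexed by
  such~$u$ agree, one for one, with those of $\Code(v0,a)$.
\item[--] If $u=1u'$, then $c^u=b^{u'}$. So the predicates indexed by
  such~$u$ agree, one for one, with those of $\Code(v1,b)$.
\item[--] The string $u=\lambda$ occurs only in $\Least(v,c)$. For $c'<c$ its
  predicate agrees with $\hat g(c')\ne(a,b)$. For $c'\ge c$ its predicate is
  always true, so its monomial is~$1$.
\end{itemize}
Let~$T$ and~$T'$ be two predicates paired in this way. Each is determined by at
most~$2\ell^2$ queries, and~$E$ by at most~$\ell$, so the three are jointly
local. Lemma~\ref{lem:local} gives $\mon{E}\mon{T}\equiv\mon{E}\mon{T'}$. There
are at most~$2M^2$ pairs. Exchanging them one at a time we obtain
\[
\mon{\hat g(c)=(a,b)}\,\Code(v,c)\ \equiv\
\First_{\hat g}(c,(a,b))\,\Code(v0,a)\,\Code(v1,b).
\]
Sum this over all~$a$, $b$ and~$c$. On the left,
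$\sum_{a,b}\mon{\hat g(c)=(a,b)}\equiv1$ by Lemma~\ref{lem:local}, so the sum is
congruent to~$P_v$. On the right, Claim~\ref{cl:ghat} shows that the sum is
congruent to $P_{v0}P_{v1}$.
\end{proof}

It remains to unfold the induction. Let $\kappa=B^{O(1)}$ bound the costs of the
congruences in Claims~\ref{cl:ends} and~\ref{cl:step}, and let~$\kappa_i$ be the
largest cost of $1+P_v$ with $|v|=\ell-i$. Then $\kappa_0\le\kappa$. The identity
\[
1+P_v=(P_v+P_{v0}P_{v1})+P_{v0}\,(1+P_{v1})+(1+P_{v0})
\]
and the bound $|P_{v0}|\le M$ give $\kappa_{i+1}\le\kappa+(M+1)\kappa_i$. Hence
$\kappa_\ell\le(M+2)^\ell\kappa\le M^{\ell+1}\kappa$. Finally
$1=(1+P_\lambda)+P_\lambda$, so $\cost{1}\le\kappa_\ell+\kappa=B^{O(1)}$.
\end{proof}

For~$\ResP$ the induction can be carried out as it stands, and least preimages
are not needed.

\begin{lemma}\label{lem:resp}
$\EDEC(H,s,w,D)$ has a $\ResP$ refutation of size $(NM^\ell)^{O(1)}$.
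\end{lemma}

\begin{proof}
In~$\ResP$ the sum of two linear equations is derived from them in a constant
number of steps. So, as in~\eqref{eq:basic}, we derive $X_{r_j}=1$ for each
$j\in[2M]$, and weaken it to the clause
\[
O_j:=\bigvee_{k\in[w]}\bigvee_{i\in r_j}X[k,i].
\]
The rest of the refutation is in Resolution, and we describe it as a strategy
for a Prover~\cite{pudgames}. The Prover keeps a record of values of variables.
He may query a variable or forget values, and he wins when his record falsifies
a clause. A strategy whose states form an acyclic graph with~$\sigma$ nodes, each
state determining the record, gives a Resolution refutation of length at
most~$\sigma$. We say that he \emph{holds} a monomial if all its variables have
value~$1$ in his record. He has three routines, each of which either succeeds or
ends in a win.

\emph{Reading~$\pi(k)$.} He queries $X[k,0],\ldots,X[k,m]$ until he finds a~$1$,
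and forgets the zeros. If there is no~$1$, he wins by querying the chain~(D2) in
order. By reading repeatedly he follows a decision tree and comes to
hold~$X^\gamma$ for one of its leaves~$\gamma$.

\emph{Recording a predicate.} Suppose he holds~$X^\gamma$, where $|\gamma|\le D$
and~$\gamma$ determines~$T$. If~$T$ is false at~$\gamma$ and he holds~$\mon{T}$,
he has won by~(D4). If~$T$ is true at~$\gamma$, he acquires~$\mon{T}$ as
follows. Each~$\alpha$ in~$\mon{T}$ conflicts with~$\gamma$ at some~$k$. He
queries $X[k,\alpha(k)]$, which must be~$0$ by~(D1), and then $Y[\alpha]$, which
must be~$1$ by~(D5). He keeps only the second value.

\emph{Finding a preimage.} Given $j\in K\times\{0,1\}$, he queries the variables
of~$O_j$ until he finds $X[k,i]=1$, and forgets the zeros. As in
Claim~\ref{cl:g}, this forces $g(c)=j$ for a known~$c$. If he ever holds two
values for one~$k$, he has won by~(D1). Given $(a,b)\in K\times K$, he does
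this~$\ell$ times. He obtains $c\in K$ and holds~$X^\gamma$ for a pattern of size
at most~$\ell$ that forces $\hat g(c)=(a,b)$.

We define a recursive procedure that, given~$v$, finds some~$c$ and adds
$\Val(v,c)$ to the record. If $|v|=\ell$, the Prover reads $c=\delta(v)$ and
records this predicate. Otherwise he first obtains $\Val(v0,a)$ and
$\Val(v1,b)$, and then~$c$ and a pattern~$\gamma$ that forces $\hat g(c)=(a,b)$.
Next he takes each predicate~$T$ of $\Val(v,c)$ in turn, together with its
partner~$T'$ from the proof of Claim~\ref{cl:step}. He extends~$\gamma$ to a
pattern of size at most~$D$ that determines both, and they have the same value
there. He holds~$\mon{T'}$, so he either wins or records~$T$. Then he forgets
the extension of~$\gamma$. When the call ends, he forgets everything acquired
during it except $\Val(v,c)$.

The call for $v=\lambda$ ends with the Prover holding $\mon{c^c=\delta(c)}$.
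This monomial contains $Y[\emptyset]$, so~(D4) is falsified. A state is
determined by the current string~$v$, by $O(\ell)$ elements of~$K$, and by a
constant number of patterns and of counters bounded by $(NM)^{O(1)}$. Every step
advances the procedure, so the graph of states is acyclic, and it has
$(NM^\ell)^{O(1)}$ nodes.
\end{proof}

\section{Proofs of the hardness results}\label{sec:hardness}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We may assume that~$n$ is large. Take~$\DY_n$ and~$\DN_n$ from
Section~\ref{sec:cert}, let $\ell:=\lceil\log(w_n\Delta_n)\rceil$, and set
\[
G(H,s):=\DEC(H,s,w_n),\qquad G^*(H,s):=\EDEC(H,s,w_n,5\ell^2).
\]
These formulas depend only on the instance, and not on any certificate. The
first is computable in polynomial time. There are $n^{O(\log^2n)}$ patterns of
size at most~$5\ell^2$, so the second is computable in time $2^{O(\log^3n)}$.

Both formulas are satisfiable when the instance is $w_n$-solvable, so
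Lemma~\ref{lem:dist} gives~(a). Statement~(b) follows from
Lemmas~\ref{lem:dist}, \ref{lem:cp}, \ref{lem:ns} and~\ref{lem:resp}, because
the certificate has at most~$n$ checks and $M^\ell=2^{O(\log^2n)}$.
Statement~(c) is Lemma~\ref{lem:hybrid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that Cutting Planes is weakly automatizable in time~$t$, which we may
take to be non-decreasing. Given an instance~$I$, run the algorithm on~$G(I)$
with $S:=n^c$. By~(a) and~(b), this accepts~$\DN_n$ with probability $1-o(1)$
and~$\DY_n$ with probability~$o(1)$. By~(c), LPN can be broken in time
$t(n^{O(1)})+n^{O(1)}$. This bound is polynomial, quasi-polynomial or
subexponential whenever~$t$ is.

For Nullstellensatz and~$\ResP$, use~$G^*(I)$ and
$S:=\lceil2^{c\log^3n}\rceil$ instead. For Polynomial Calculus, increase~$c$ to
allow for its simulation of Nullstellensatz. In each case LPN can be broken in
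time
\begin{equation}\label{eq:time}
t\big(2^{O(\log^3n)}\big)+2^{O(\log^3n)},
\end{equation}
which is quasi-polynomial if~$t$ is.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

A stronger assumption gives a stronger bound. If, for some $\epsilon>0$, LPN
cannot be broken in time~$2^{n^\epsilon}$, then~\eqref{eq:time} shows that
Nullstellensatz, Polynomial Calculus and~$\ResP$ are not weakly automatizable in
time $\exp(\exp(o(\log^{1/3}L)))$ on inputs of length~$L$. To exclude all
subexponential times, as we did for Cutting Planes, one would want a polynomial
reduction. Our superpolynomial loss comes entirely from the weak pigeonhole
principle.

Our method does not reach Resolution, and the proof of Lemma~\ref{lem:resp}
shows what is missing. The only inferences outside Resolution are those that
derive the clauses~$O_j$ by adding linear equations. It would suffice to find
another way of hiding a large family of clauses with small overlap, in which
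each clause has a short Resolution derivation. The same step ties our algebraic
results to characteristic two. We do not know whether Nullstellensatz over the
reals, Sherali--Adams or Sum-of-Squares, with size counted in monomials, can be
weakly automated in quasi-polynomial time.

\appendix

\section{Formulas DEC and EDEC}\label{sec:appendix}

Let $H\in\F^{h\times m}$ and $s\in\F^h$. Every chain below has its own sum and
carry variables. The formula $\DEC(H,s,w)$ consists of (D1)--(D3), and
$\EDEC(H,s,w,D)$ consists of (D1)--(D5).

\begin{center}
{\small
\begin{tabular}{rll}
(D1) & $\bar X[k,i]\vee\bar X[k,i']$
     & $k\in[w]$, $0\le i<i'\le m$,\\[3pt]
(D2) & $\Chain\big((X[k,i])_{0\le i\le m},\,1\big)$, and $\bar Q$ for each of its carries $Q$
     & $k\in[w]$,\\[3pt]
(D3) & $\Chain\big((X[k,i])_{k\in[w],\,i\in[m],\,H_{\rho,i}=1},\,s_\rho\big)$
     & $\rho\in[h]$,\\[3pt]
(D4) & $\bar Y[\alpha]\vee\bigvee_{k\in\Dom(\alpha)}\bar X[k,\alpha(k)]$
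     & $|\alpha|\le D$,\\[3pt]
(D5) & $Y[\alpha]\vee X[k,\alpha(k)]$
     & $|\alpha|\le D$, $k\in\Dom(\alpha)$.
\end{tabular}}
\end{center}

\end{document}
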